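\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\wt}{\operatorname{wt}}
\begin{document}
\title{Provably secure and linear cryptosystems using random codes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A public-key cryptosystem is constructed in which an $N$-bit plaintext is encrypted and decrypted with $O(N)$ boolean gates. Its security against chosen-ciphertext attacks is proved from the hardness of decoding a uniformly random linear code at low noise. Earlier linear cryptosystems needed special assumptions, such as the hardness of decoding sparse codes, while random codes gave $N\,\mathrm{polylog}\,N$ gates. Linear pseudorandom generators follow from random codes at constant noise, and linear signatures from a standard lattice assumption. The main tool is unconditional: for some constant $\alpha>0$, an $n\times n^{\alpha}$ matrix can be multiplied by an $n^{\alpha}\times n$ matrix with $O(n^2)$ operations, additions included.
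\end{abstract}

When Alice sends Bob a plaintext of $N$ bits, each of them does work proportional to $N$ even if no opponent is present. A basic question of cryptography is whether protection against an opponent, Oscar, has to cost more than a constant times this minimum. We measure complexity by the number of two-input boolean gates, in circuits that can be constructed in polynomial time. A procedure with security parameter $k$ is called \emph{linear} if its complexity is at most
\begin{equation}
CN+p(k), \label{linear}
\end{equation}
where $C$ is independent of $k$ and $N$, and $p$ is a fixed polynomial. The complexity is then $O(N)$ even when $k$ grows as a small power of $N$.

Kanter, Kanter and Ein-Dor \cite{KKE} proposed to reach linear complexity by giving McEliece's cryptosystem \cite{McE} a sparse public key, and they also described signatures and authentication. Their decryption is supported by simulations, and there is no proof of security. Their encryption also lets Oscar test a guess for the plaintext, by subtracting its public encoding from the ciphertext and inspecting the remainder.

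Linear encryption and signatures with proofs of security were given by Ishai, Kushilevitz, Ostrovsky and Sahai \cite{IKOS}. Their encryption needs a generalization of Alekhnovich's assumption on sparse codes \cite{Ale}, and their signatures need an exponentially strong form of it. Later linear constructions assume an exponentially hard function that already has linear complexity \cite{BIO}, or hardness for special families of codes \cite{DI,AHIKV}. The standard assumption of the subject, known as learning parity with noise (LPN) \cite{BFKL}, concerns instead a uniformly random generator matrix, which is dense. Under that assumption, Applebaum, Cash, Peikert and Sahai \cite{ACPS} obtained pseudorandom generators and private-key encryption of complexity $N\,\mathrm{polylog}\,N$. To our knowledge no linear construction from LPN was known.

The logarithms in \cite{ACPS} enter through Coppersmith's algorithm \cite{Cop,Wil}, which multiplies an $n\times n^{0.172}$ matrix by an $n^{0.172}\times n$ matrix in $n^2\,\mathrm{polylog}\,n$ operations. The width has recently been raised to $n^{1/2}$ at a cost of $n^{2+o(1)}$ operations \cite{Uzn}. Lee \cite{Lee} has shown that $O(n^2)$ bilinear products suffice below Coppersmith's exponent. That bound does not count the additions, which a cryptosystem must also perform.

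In this work we remove the logarithms. The assumptions and security notions are defined after the list, and $N$ is any polynomially bounded function of $k$.
\begin{itemize}
\item[(a)] \emph{Under low-noise LPN there is a public-key cryptosystem, secure against chosen-ciphertext attacks, with linear encryption and decryption. Its keys have $\mathrm{poly}(k)$ bits and its ciphertexts have $N+\mathrm{poly}(k)$ bits.}
\item[(b)] \emph{Under LPN with any constant flip rate $f<1/2$ there is a linear pseudorandom generator stretching $\mathrm{poly}(k)$ bits to $N$ bits.}
\item[(c)] \emph{Under the short integer solution (SIS) assumption with polynomial modulus there are collision-resistant hash functions and unforgeable signatures with linear hashing, signing and verification. Here the wiring of the circuits depends on the public key.}
\item[(d)] \emph{There is an absolute constant $c$ such that, for all $k\ge2$ and $n\ge k^c$, the product of an $n\times k$ and a $k\times n$ matrix over any ring is computed by a bilinear circuit with $O(n^2)$ operations. Only $O(n^2/k)$ of them are multiplications by constants, all constants are integers, and the circuit can be constructed in time $\mathrm{poly}(n)$.}
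\end{itemize}
A bilinear circuit computes linear forms in each input separately, multiplies pairs of these forms, and combines the products linearly. Statement (d) uses no assumption, and it is optimal up to a constant factor since there are $n^2$ outputs.

Oscar is modelled by circuits of size polynomial in $k$, and his advantage must be negligible, that is, $k^{-\omega(1)}$. As an \emph{eavesdropper} he sees the public key, chooses two plaintexts, receives the encryption of one of them, and tries to tell which. As a \emph{disruptor} he may also have Bob decrypt any other ciphertexts, before and after receiving this challenge. This is a chosen-ciphertext attack. Against a signature, he obtains signatures on plaintexts of his choice and tries to sign a new one.

The LPN assumption with flip rate $f$ states that, for every polynomial $n=n(k)$, Oscar cannot distinguish
\begin{equation}
(A,\ Ax+e) \pmod 2 \label{lpn}
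\end{equation}
from uniform. Here $A$ is a uniform $n\times k$ boolean matrix, $x$ is a uniform vector, and the bits of $e$ are independently equal to $1$ with probability $f$. \emph{Low noise} means $f=\varepsilon_0/\sqrt k$ for a sufficiently small constant $\varepsilon_0>0$. Since Oscar can add noise himself, hardness at one flip rate implies hardness at every larger rate below $1/2$.

As in \cite{ACPS}, our starting point is to use one matrix $A$ for $n$ independent secrets,
\begin{equation}
AS+E \pmod 2, \label{pad}
\end{equation}
where $S$ is a uniform $k\times n$ matrix and $E$ is an $n\times n$ noise matrix. Replacing the columns by uniform ones, one at a time, shows that (\ref{pad}) is pseudorandom under (\ref{lpn}). The difficulty is that each of its $n^2$ bits is a sum of $k$ products. We overcome it, and prove (d), by three observations.

\medskip
The \textbf{first observation} is that a single product per entry gives the right answer up to an error of a special form. Let $\Sigma=\{0,\dots,q-1\}$, where $q=2^b$ is a constant to be fixed later. Let $V(d,z)$ be the set of ring-valued functions on the grid $\Sigma^d$ that are sums of terms, each independent of at least $z$ of the $d$ coordinates. Different terms may ignore different coordinates.

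We need sets that are far from containing one another. \emph{For every $r\ge1$ there are $2^r$ subsets of a $16r$-element set, each of size $8r$, such that $|P\setminus P'|\ge2r$ for any two of them.} Indeed, the greedy Gilbert--Varshamov construction gives at least $2^{8r(1-H_2(1/4))}\ge2^r$ binary words of length $8r$ at mutual distance at least $2r$, where $H_2$ is the binary entropy. To a word $\omega$ assign the set $\{(j,\omega_j):1\le j\le 8r\}$.

Let $m=\lceil\log_2k\rceil$ and put
\begin{equation}
K=2^m,\qquad H=q^{16m},\qquad n_0=q^{128bm},\qquad d=16m+256bm, \label{par}
\end{equation}
so that $q^d=Hn_0^2$. Write a grid point as $(y,x)$ with $y\in\Sigma^{16m}$ and $x\in\Sigma^{256bm}$. The construction with $r=m$ gives sets $P_1,\dots,P_K$ of $y$-coordinates. With $r=16bm$ it gives $H$ sets $R_h$ of $x$-coordinates, one for each $h\in\Sigma^{16m}$. A bar denotes the complement within the relevant group of coordinates, and $x_R$ is the restriction of $x$ to $R$.

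Consider $H$ unrelated products $A_hS_h$, where $A_h$ is $n_0\times K$ and $S_h$ is $K\times n_0$. Index the rows of $A_h$ by $\Sigma^{R_h}$ and the columns of $S_h$ by $\Sigma^{\bar R_h}$. The function
\begin{equation}
Z(y,x)=\sum_{l=1}^K A_y(x_{R_y},l)\,S_y(l,x_{\bar R_y}) \label{Z}
\end{equation}
then lists every entry of every product exactly once. With $[\,\cdot\,]$ denoting an indicator, define
\begin{equation}
\begin{aligned}
F_{h,l}(y,x)&=[\,y_{P_l}=h_{P_l}\,]\;A_h(x_{R_h},l), &\qquad F&=\sum_{h,l}F_{h,l},\\
G_{h,l}(y,x)&=[\,y_{\bar P_l}=h_{\bar P_l}\,]\;S_h(l,x_{\bar R_h}), & G&=\sum_{h,l}G_{h,l}.
\end{aligned} \label{FG}
\end{equation}
We claim that, for the pointwise product $FG$,
\begin{equation}
F,\quad G,\quad FG-Z\ \in\ V(d,2m). \label{identity}
\end{equation}
Each $F_{h,l}$ and each $G_{h,l}$ ignores half of the coordinates, which proves the claim for $F$ and $G$. The product $F_{h,l}G_{h',l'}$ ignores the $y$-coordinates in $P_{l'}\setminus P_l$ and the $x$-coordinates in $R_{h'}\setminus R_h$. There are at least $2m$ of these unless $(h,l)=(h',l')$. In that case the two indicators multiply to $[y=h]$, and so $\sum_{h,l}F_{h,l}G_{h,l}=Z$. This proves (\ref{identity}). The idea of multiplying sums, and then removing cross terms that depend on fewer indices, goes back to Winograd and to Pan's trilinear aggregation \cite{Pan}.

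\medskip
The \textbf{second observation} is that a function in $V(d,z)$ is determined by its values on a small part of the grid. For $a,x\in\Sigma^d$, write $a\preceq x$ if $a_j\in\{0,x_j\}$ for all $j$. Every function on the grid has a unique expansion
\begin{equation}
\phi(x)=\sum_{a}\hat\phi(a)\,[a\preceq x]. \label{expand}
\end{equation}
Yates's algorithm \cite{Yates} passes from the coefficients $\hat\phi$ to the values in $d$ sweeps. Sweep $j$ adds, to each entry with $a_j\ne0$, the entry obtained by setting $a_j=0$. The same sweeps with subtractions invert the map. Either direction costs at most $dq^d$ operations.

Let $W(d,z)$ be the set of points with at least $z$ zero coordinates. If $\phi$ ignores coordinate $j$, then $\hat\phi(a)=0$ whenever $a_j\neq0$. Conversely, $[a\preceq x]$ ignores every coordinate at which $a$ vanishes. Hence \emph{$\phi\in V(d,z)$ if and only if $\hat\phi$ is supported on $W(d,z)$.}

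Setting a coordinate to zero never leads out of $W(d,z)$, so the inverse sweeps can be run inside this set, as in trimmed M\"obius inversion \cite{BHKK}. Therefore \emph{the coefficients of $\phi\in V(d,z)$ are obtained from its values on $W(d,z)$ with at most $d\,|W(d,z)|$ subtractions.} If $z\ge\gamma d$ and $q\ge 2\mathrm e/\gamma$, then
\begin{equation}
|W(d,z)|\le\binom dz q^{d-z}\le\Big(\frac{\mathrm e}{\gamma q}\Big)^{z}q^d\le2^{-z}q^d. \label{W}
\end{equation}

It remains to pass from the coefficients to the whole table of values. Yates's algorithm would lose the factor $d=\Theta(\log k)$, and this is the loss that has to be avoided.

\medskip
The \textbf{third observation} is that an error-correcting code removes this factor when many functions are evaluated together.

\emph{There is an absolute constant $C_0\ge2\mathrm e$ with the following property. Fix $0<\gamma<1$ and $q\ge C_0/\gamma$. There is an integer $t$ such that, for all large $d$, all $\gamma d\le z\le d$ and all $M\ge d^t$, the tables of $M$ functions in $V(d,z)$ can be computed from their coefficients with}
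\begin{equation}
O(Mq^d)\ +\ d^{O(1)}M\,|W(d,z)| \label{eval}
\end{equation}
\emph{operations. The first term counts only additions. The second counts additions and multiplications by integer constants. The implied constants depend only on $\gamma$.}

We begin with the code. It is Spielman's \cite{Spi}, and we recall the argument because we need it over the integers. The lossless expanders of \cite{CRVW} provide constants $\Delta\ge2$ and $0<\delta_0<1$ such that, for every power of two $v>1/\delta_0$, one can construct in polynomial time a bipartite graph of the following kind. It has $v$ left vertices of degree $\Delta$ and $v/2$ right vertices, and every set $X$ of at most $\delta_0v$ left vertices has at least $3\Delta|X|/4$ neighbours. At least $\Delta|X|/2\ge|X|$ of these neighbours receive exactly one edge from $X$. So over every field the $(v/2)\times v$ adjacency matrix $L_v$ satisfies
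\begin{equation}
\wt(L_vx)\ge\wt(x)\qquad\text{whenever }\wt(x)\le\delta_0v, \label{exp}
\end{equation}
where $\wt$ is the Hamming weight. For $v$ a power of two, define a $4v\times v$ integer matrix by $\Gamma_vx=(x,x,x,x)$ if $v\le1/\delta_0$, and otherwise by
\begin{equation}
\Gamma_vx=(x,\ y,\ L_{2v}y),\qquad y=\Gamma_{v/2}L_vx .
\end{equation}
Its transpose maps $(x,y,w)$ to $x+L_v^T\Gamma_{v/2}^T(y+L_{2v}^Tw)$, and so costs $O(v)$ additions.

Over every field, $x\ne0$ implies $\wt(\Gamma_vx)>\delta_0v$. This is clear in the base case, and also if $x$ or $y$ has weight above $\delta_0v$. Otherwise $L_vx\ne0$ by (\ref{exp}), so $\wt(y)>\delta_0v/2$ by induction, and $\wt(L_{2v}y)\ge\wt(y)$ by (\ref{exp}) again.

Given $u\ge4$, take the largest power of two $v$ with $4v\le u$, so that $v>u/8$. Pad $\Gamma_v$ with zero rows to a $u\times v$ matrix $\Gamma$, and put $\delta=\delta_0/8$. After any $\delta u$ or fewer rows are deleted, $\Gamma$ still has rank $v$ modulo every prime. The remaining rows therefore generate $\mathbb Z^v$. Thus, for every set $U$ of at least $(1-\delta)u$ row indices, there is an integer $u\times v$ matrix $D_U$ with
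\begin{equation}
\Gamma^TD_U=\mathrm{Id},\qquad\text{all rows of $D_U$ outside $U$ being zero.} \label{inverse}
\end{equation}
Coppersmith \cite{Cop} used Vandermonde matrices in a similar way, to fit data into a prescribed pattern of zeros. We use (\ref{inverse}) to lower the dimension of the grid by one.

Let $t=\lceil(2/\gamma)\ln(1/\delta)\rceil$ and $C_0=32(2\ln(1/\delta)+1)$, so that $q\ge32t$. Suppose that $z'\ge\gamma d'/2$. Take $u=(d')^t$, and index the rows of $\Gamma$ by the $t$-tuples $\mathbf j=(j_1,\dots,j_t)$ of coordinates. For $a\in W(d',z')$, let $U(a)$ be the set of tuples such that $a_{j_i}=0$ for some $i$. The fraction of tuples outside $U(a)$ is at most $(1-\gamma/2)^t\le\delta$, so (\ref{inverse}) applies to it.

Let $\phi=(\phi_1,\dots,\phi_v)$ be a vector of functions in $V(d',z')$. Define a vector $\psi=(\psi_{\mathbf j})$ of $u$ such functions through its coefficients,
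\begin{equation}
\hat\psi(a)=D_{U(a)}\,\hat\phi(a),\qquad a\in W(d',z'). \label{down}
\end{equation}
Then $\Gamma^T\hat\psi(a)=\hat\phi(a)$ for every $a$. The matrix $\Gamma^T$ does not depend on $a$, so the same relation holds between the values, by (\ref{expand}).

The coefficient $\hat\psi_{\mathbf j}(a)$ vanishes unless $a_{j_i}=0$ for some $i$. Sort the terms of $\psi_{\mathbf j}$ according to the least such $i$, and call the resulting parts $\psi_{\mathbf j,1},\dots,\psi_{\mathbf j,t}$. Then
\begin{equation}
\psi_{\mathbf j}(x)=\sum_{i=1}^t\psi_{\mathbf j,i}(x),\qquad \phi(x)=\Gamma^T\psi(x). \label{up}
\end{equation}
The part $\psi_{\mathbf j,i}$ ignores coordinate $j_i$. As a function of the other coordinates it belongs to $V(d'-1,z'-1)$, and its coefficients are among those computed in (\ref{down}). We have thus reduced the evaluation of $v$ functions in $V(d',z')$ to that of $tu\le8tv$ functions in $V(d'-1,z'-1)$. Equation (\ref{down}) costs at most $2uv|W(d',z')|$ operations, and (\ref{up}) costs $O(tvq^{d'})$ additions.

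Apply this step $I=\lceil\log_2d\rceil$ times, starting from $M_0=M$ functions. At level $i$ there are $M_i$ functions in $V(d-i,z-i)$. For large $d$ we have $z-i\ge\gamma d/2$ throughout, as the step requires. Split the functions into batches of the size $v$ belonging to that level, and fill the last batch with zeros. Since $v\le d^t\le M$, induction gives $M_i\le M_{i+1}\le16tM_i$. As $q\ge32t$,
\begin{equation}
M_i\,q^{d-i}\le2^{-i}Mq^d . \label{geom}
\end{equation}
The additions in (\ref{up}) therefore sum to $O(Mq^d)$ over all levels. At level $I$ use Yates's algorithm, which costs at most $d\,2^{-I}Mq^d\le Mq^d$ additions. Finally, $M_i\le(16t)^IM=d^{O(1)}M$, and appending zeros shows that $|W(d-i,z-i)|\le|W(d,z)|$. So all uses of (\ref{down}) together cost $d^{O(1)}M|W(d,z)|$. This proves (\ref{eval}).

\medskip
We now combine the three observations to prove (d). Fix an integer $b\ge1$ with $2^b\ge136C_0b$, and put $\gamma=1/(136b)$. Then $q\ge C_0/\gamma$, and the parameters (\ref{par}) satisfy $2m\ge\gamma d$. By (\ref{W}), the set $W=W(d,2m)$ has
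\begin{equation}
|W|\le q^d/K^2 . \label{Wsmall}
\end{equation}
For bounded $k$ the ordinary algorithm proves (d), so let $k$ be large. Since $m=O(\log k)$, there is an integer $c\ge2$ with $k^c\ge Hn_0d^t$ for all such $k$.

Let $n\ge k^c$. Pad the inner dimension to $K$, and cut the product into $\lceil n/n_0\rceil^2$ products of an $n_0\times K$ by a $K\times n_0$ matrix. Collect these into $M$ groups of $H$, padding with zeros where needed. Then
\[
M\ge d^t,\qquad Mq^d\le(n+n_0)^2+Hn_0^2\le5n^2 .
\]
Carry out the following steps for all groups together.
\begin{itemize}
\item[(i)] Find the coefficients of $F$ and $G$. Each of the $2HK$ summands in (\ref{FG}) is a function of $d/2$ coordinates, and its table consists of inputs and zeros. Transform these tables and add the results. Since $HK\le q^{d/4}$, this costs $O(HKd\,q^{d/2})=O(q^d)$ additions and subtractions per group.
\item[(ii)] Compute the tables of $F$ and $G$ by the third observation, and multiply them pointwise.
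\item[(iii)] Compute $Z$ on $W$ directly from (\ref{Z}). This costs at most $2K|W|\le2q^d/K$ operations per group.
\item[(iv)] The function $J=FG-Z$ is now known on $W$, and it lies in $V(d,2m)$ by (\ref{identity}). Find its coefficients by the second observation and its table by the third.
\item[(v)] Output $Z=FG-J$.
\end{itemize}
By (\ref{Wsmall}), $d^{O(1)}M|W|=O(n^2/k)$. So the total is $O(n^2)$ operations, of which $O(n^2/k)$ are multiplications by constants.

Every other multiplication takes a linear form in the first matrix times a linear form in the second. The circuit is therefore bilinear, and commutativity is never used. The greedy construction of the sets takes time $2^{O(m)}$, and the matrices $D_U$ are found in polynomial time from the Hermite normal form \cite{KB}. This completes the proof of (d). Modulo $2$, each operation is at most one boolean gate.

\medskip
We turn to the generator (b). Sampling the noise in (\ref{pad}) consumes more random bits than (\ref{pad}) produces. Following \cite{AIK,ACPS}, we recover the unused randomness by hashing. We use an unconditional theorem of \cite{IKOS}: for every $L$ there is a pairwise independent family $h_\kappa:\{0,1\}^L\to\{0,1\}^L$, with a key $\kappa$ of $O(L)$ bits, such that $(\kappa,x)\mapsto h_\kappa(x)$ has complexity $O(L)$. Other input and output lengths are obtained by padding and truncation.

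By increasing $f$ we may assume that it is a positive multiple of $2^{-\nu}$ for a constant $\nu$, and still below $1/2$. Fix a rational $\theta>0$ with $H_2(f)\le1-4\theta$, and let $n=k^c$. A uniform string $\rho$ of $\nu n^2$ bits determines a noise matrix $E(\rho)$, in which an entry is $1$ if its block of $\nu$ bits, read as an integer, is less than $2^\nu f$. Define
\begin{equation}
\mathcal G(\kappa,A,S,\rho)=\big(\kappa,\ AS+E(\rho),\ h_\kappa(\rho)\big), \label{prg}
\end{equation}
where $h_\kappa(\rho)$ has $\ell=(\nu-1)n^2+\lfloor2\theta n^2\rfloor$ bits. By (d), the complexity of $\mathcal G$ is $O(n^2)$. For large $k$ its output is longer than its input by $\lfloor2\theta n^2\rfloor-2nk\ge\theta n^2$ bits.

To see that the output is pseudorandom, condition on $E(\rho)=E_0$. Then $\rho$ is uniform on a set of size $2^{\nu n^2}\Pr[E=E_0]$. By Hoeffding's inequality, except with probability $2^{-\Omega(n^2)}$ over $E_0$,
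\[
\Pr[E=E_0]\ge2^{-(H_2(f)+\theta)n^2}.
\]
In that case $\rho$ has min-entropy at least $(\nu-1+3\theta)n^2\ge\ell+\theta n^2$. The leftover hash lemma \cite{HILL} states that a pairwise independent hash of such a source to $\ell$ bits is within distance $2^{-\theta n^2/2}$ of uniform, even given the key. So $h_\kappa(\rho)$ may be replaced by a uniform string independent of $(\kappa,A,S,E)$. The remaining component is (\ref{pad}), which is pseudorandom.

Now iterate $\mathcal G$, each time releasing the surplus bits and keeping the rest as the next seed. Replacing the outputs of successive rounds by uniform strings shows that the released stream $\mathcal G^*(\sigma)$ is pseudorandom for a uniform initial seed $\sigma$. Producing $N$ bits takes at most $N/(\theta n^2)+1$ rounds, and hence $O(N+k^{2c})$ gates. This proves (b).

\medskip
The public-key cryptosystem combines this stream with an authentication tag, in the standard hybrid manner \cite{CS,IKOS}. Under low-noise LPN there is a polynomial-time public-key system $(\mathrm{Enc},\mathrm{Dec})$ that has negligible decryption error and is secure against chosen-ciphertext attacks \cite{DMN,KMP}. We use it only to transmit the seed, after enlarging its security parameter polynomially so that a seed fits in one plaintext. Bob's keys are the keys of that system. Low-noise LPN also implies LPN with $f=1/4$, so $\mathcal G^*$ is available.

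To encrypt a plaintext $s\in\{0,1\}^N$, Alice chooses a uniform seed $\sigma$. She reads from $\mathcal G^*(\sigma)$ an $N$-bit pad $\pi$ and a key $\mu$ for a pairwise independent hash from $N$ bits to $k$ bits. She sends
\begin{equation}
\xi=\mathrm{Enc}(\sigma),\qquad \zeta=s+\pi \pmod 2,\qquad \tau=h_\mu(\zeta). \label{cipher}
\end{equation}
Bob recovers $\sigma$ from $\xi$ and recomputes $\pi$ and $\mu$. He rejects if $\mathrm{Dec}$ rejects or if $\tau\ne h_\mu(\zeta)$, and otherwise he outputs $\zeta+\pi$. Only $O(N+k)$ stream bits are needed, so both procedures satisfy (\ref{linear}). The lengths of the keys and of the ciphertext are as stated in (a).

Let Oscar be a disruptor whose challenge is $(\xi^*,\zeta^*,\tau^*)$, made from the seed $\sigma^*$. We alter his experiment in four steps.
\begin{itemize}
\item[(i)] After the challenge, answer queries with $\xi=\xi^*$ by using $\sigma^*$ directly. This matters only if $\xi^*$ would be decrypted incorrectly.
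\item[(ii)] Let $\xi^*$ encrypt the zero string in place of $\sigma^*$. A noticeable change would break $(\mathrm{Enc},\mathrm{Dec})$, since all other queries can be passed to its decryption oracle.
\item[(iii)] The seed $\sigma^*$ now enters only through $\mathcal G^*(\sigma^*)$. By (b), we may replace $(\pi^*,\mu^*)$ by uniform strings.
\item[(iv)] After the challenge, reject every query with $\xi=\xi^*$. In this experiment Oscar's view depends on $\mu^*$ only through $\tau^*$. A permitted query $(\xi^*,\zeta,\tau)$ with $\zeta=\zeta^*$ has a wrong tag. One with $\zeta\ne\zeta^*$ has a correct tag with probability $2^{-k}$, by pairwise independence. The two experiments agree until such a correct tag occurs.
\end{itemize}
Each step changes Oscar's advantage negligibly. In the last experiment $\zeta^*$ is uniform whichever plaintext was encrypted, so his advantage is zero. This proves (a).

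The argument used nothing about $(\mathrm{Enc},\mathrm{Dec})$ beyond its security and correctness. Under constant-noise LPN it therefore makes \emph{any} chosen-ciphertext secure public-key system linear.

\medskip
A digital signature has to be checked without a shared secret, and for this we use Ajtai's hash function \cite{Ajtai}. Let $n=k^c$, let $T$ be the least power of two with $T\ge n$, and put $Q=T^8$ and $w=\log_2Q=O(\log k)$. Alice publishes a uniform $Tn\times k$ matrix $A$ modulo $Q$. The SIS assumption states that Oscar cannot find a nonzero integer vector $x$ with $A^Tx=0\pmod Q$ and $\|x\|_2\le T^5$. For these parameters it follows from the worst-case hardness of approximating the shortest independent vectors problem in dimension $k$ within polynomial factors \cite{Ajtai,MR}.

The hash function is
\begin{equation}
X\longmapsto A^TX\pmod Q,\qquad X\in\{0,\dots,T^4-1\}^{Tn\times n}. \label{hash}
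\end{equation}
It maps $Tn^2w/2$ bits to $knw$ bits. If two inputs collide, a nonzero column of their difference solves SIS, since its norm is at most $\sqrt{Tn}\,T^4\le T^5$.

An addition or subtraction modulo $Q$ costs $O(w)$ gates. It therefore suffices to compute (\ref{hash}) with $O(Tn^2)$ of these and no multiplications. Consider first the transposed map $S\mapsto AS$, for $S$ of size $k\times n$. Cut $A$ into $T$ blocks of $n$ rows, and apply (d) to each block. The linear forms in $A$ are constants fixed by the public key. The $O(n^2)$ linear forms in $S$ that they multiply are the same for all $T$ blocks.

For each such form $\beta$, tabulate the multiples $jT^i\beta$ for $0\le j<T$ and $0\le i<8$, as in the method of four Russians \cite{ADKF}. This takes at most $8T$ additions per form. Writing a constant in base $T$ expresses its product with $\beta$ as a sum of eight table entries, and the wiring selects these entries. The $O(n^2/k)$ remaining multiplications by constants in each block take $O(w)=O(\log k)$ additions each, by repeated doubling. Hence $S\mapsto AS$ costs $O(Tn^2)$ additions and subtractions.

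Reversing the wires of a linear circuit computes the transposed map, with size at most a constant times the original number of gates, inputs and outputs \cite{BCS}. So the complexity of (\ref{hash}) is linear in its input length.

For large $k$, (\ref{hash}) compresses by a factor of at least two. Merkle--Damg\aa rd chaining \cite{MD} therefore gives a linear collision-resistant hash from $N$ bits to $knw$ bits. Collision resistance with this compression implies one-wayness, and one-way functions give unforgeable polynomial-time signatures \cite{Rom}. Alice signs the hash value with such a scheme, at a cost polynomial in $k$ alone. A forgery by Oscar yields either a collision or a forged signature on a new hash value. This proves (c).

\medskip
In conclusion, the linear complexity sought in \cite{KKE} does not require a sparse public code, or any assumption about one. Uniformly random codes suffice for encryption and for the integrity of the ciphertext, and random lattices suffice for signatures. Sparse codes still appear, but only as a means of computation, in the third observation.

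The results are asymptotic. Our exponent $c$ is very large, and so is the degree of $p$ in (\ref{linear}), so we make no claim of practical speed. For the same reason, (d) covers much thinner matrices than the $n^{2+o(1)}$ algorithms do. It remains open how small $c$ can be made, and whether linear signatures follow from LPN alone.

\begin{thebibliography}{99}
\bibitem{KKE} I. Kanter, E. Kanter and L. Ein-Dor, Secure and linear cryptosystems using error-correcting codes, arXiv:cond-mat/0008392 (2000).
\bibitem{McE} R. J. McEliece, A public-key cryptosystem based on algebraic coding theory, DSN Progress Report 42-44 (1978).
\bibitem{IKOS} Y. Ishai, E. Kushilevitz, R. Ostrovsky and A. Sahai, Cryptography with constant computational overhead, STOC 2008.
\bibitem{Ale} M. Alekhnovich, More on average case vs approximation complexity, FOCS 2003.
\bibitem{BIO} J. Baron, Y. Ishai and R. Ostrovsky, On linear-size pseudorandom generators and hardcore functions, Theor. Comput. Sci. \textbf{554} (2014).
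\bibitem{DI} E. Druk and Y. Ishai, Linear-time encodable codes meeting the Gilbert--Varshamov bound and their cryptographic applications, ITCS 2014.
\bibitem{AHIKV} B. Applebaum, N. Haramaty, Y. Ishai, E. Kushilevitz and V. Vaikuntanathan, Low-complexity cryptographic hash functions, ITCS 2017.
\bibitem{BFKL} A. Blum, M. Furst, M. Kearns and R. Lipton, Cryptographic primitives based on hard learning problems, CRYPTO 1993.
\bibitem{ACPS} B. Applebaum, D. Cash, C. Peikert and A. Sahai, Fast cryptographic primitives and circular-secure encryption based on hard learning problems, CRYPTO 2009.
\bibitem{Cop} D. Coppersmith, Rapid multiplication of rectangular matrices, SIAM J. Comput. \textbf{11} (1982) 467.
\bibitem{Wil} R. Williams, New algorithms and lower bounds for circuits with linear threshold gates, arXiv:1401.2444, Appendix A.
\bibitem{Uzn} P. Uzna\'nski, Rectangular matrix multiplication from polynomial products, arXiv:2610.10494; A. Amanov, M. van den Berg and J. Zuiddam, Multiplying matrices via polynomials: exposition and barriers, arXiv:2610.30054.
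\bibitem{Lee} K. Lee, Optimal bilinear complexity for thin rectangular matrix multiplication, arXiv:2612.07975.
\bibitem{Pan} S. Winograd, A new algorithm for inner product, IEEE Trans. Comput. \textbf{C-17} (1968) 693; V. Ya. Pan, New fast algorithms for matrix operations, SIAM J. Comput. \textbf{9} (1980) 321.
\bibitem{Yates} F. Yates, \emph{The Design and Analysis of Factorial Experiments} (1937).
\bibitem{BHKK} A. Bj\"orklund, T. Husfeldt, P. Kaski and M. Koivisto, Trimmed Moebius inversion and graphs of bounded degree, STACS 2008.
\bibitem{Spi} D. A. Spielman, Linear-time encodable and decodable error-correcting codes, IEEE Trans. Inf. Theory \textbf{42} (1996) 1723.
\bibitem{CRVW} M. Capalbo, O. Reingold, S. Vadhan and A. Wigderson, Randomness conductors and constant-degree lossless expanders, STOC 2002.
\bibitem{KB} R. Kannan and A. Bachem, Polynomial algorithms for computing the Smith and Hermite normal forms of an integer matrix, SIAM J. Comput. \textbf{8} (1979) 499.
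\bibitem{AIK} B. Applebaum, Y. Ishai and E. Kushilevitz, On pseudorandom generators with linear stretch in $\mathrm{NC}^0$, Comput. Complexity \textbf{17} (2008) 38.
\bibitem{HILL} J. H\aa stad, R. Impagliazzo, L. Levin and M. Luby, A pseudorandom generator from any one-way function, SIAM J. Comput. \textbf{28} (1999) 1364.
\bibitem{CS} R. Cramer and V. Shoup, Design and analysis of practical public-key encryption schemes secure against adaptive chosen ciphertext attack, SIAM J. Comput. \textbf{33} (2003) 167.
\bibitem{DMN} N. D\"ottling, J. M\"uller-Quade and A. Nascimento, IND-CCA secure cryptography based on a variant of the LPN problem, ASIACRYPT 2012.
\bibitem{KMP} E. Kiltz, D. Masny and K. Pietrzak, Simple chosen-ciphertext security from low-noise LPN, PKC 2014.
\bibitem{Ajtai} M. Ajtai, Generating hard instances of lattice problems, STOC 1996.
\bibitem{MR} D. Micciancio and O. Regev, Worst-case to average-case reductions based on Gaussian measures, SIAM J. Comput. \textbf{37} (2007) 267.
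\bibitem{ADKF} V. Arlazarov, E. Dinic, M. Kronrod and I. Farad\v zev, Dokl. Akad. Nauk SSSR \textbf{194} (1970) 487.
\bibitem{BCS} P. B\"urgisser, M. Clausen and M. A. Shokrollahi, \emph{Algebraic Complexity Theory} (Springer, 1997), Chapter 13.
\bibitem{MD} R. Merkle, One way hash functions and DES, CRYPTO 1989; I. Damg\aa rd, A design principle for hash functions, CRYPTO 1989.
\bibitem{Rom} J. Rompel, One-way functions are necessary and sufficient for secure signatures, STOC 1990.
\end{thebibliography}
\end{document}
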